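\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\Yc}{Y^{\rm cap}}
\newcommand{\Ym}{Y^{\rm mass}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\supp}{supp}

\title{Brownian motion in three dimensions is finitely ramified}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W$ be a Brownian motion in $\R^3$. We prove that almost surely any two disjoint compact sets can be separated in the range of $W$ by removing finitely many local cut points. We deduce this from a theorem on critical percolation: for the Gaussian free field on the cable graph of $\Z^3$, the maximal number of disjoint crossings of an annulus by the critical level set has a stretched exponential tail, uniformly in the size of the annulus.

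\bigskip

Soit $W$ un mouvement brownien dans $\R^3$. Nous montrons que, presque s\^urement, deux compacts disjoints quelconques peuvent \^etre s\'epar\'es dans la trajectoire de $W$ en retirant un nombre fini de points de coupure locaux. Ce r\'esultat d\'ecoule d'une borne, uniforme en l'\'echelle, sur le nombre de travers\'ees disjointes d'un anneau par l'ensemble de niveau critique du champ libre gaussien sur le graphe m\'etrique de $\Z^3$.
\end{abstract}

\section{Introduction}

Let $W$ be a Brownian motion in $\R^d$. We call $W(t)$ a \emph{local cut point} if it is visited only once and $W[t-\delta,t)\cap W(t,t+\delta]=\emptyset$ for some $\delta\in(0,t)$. For $d\ge4$ the path is simple \cite{DEK}. For $d=2,3$ its self-intersections are dense, but Burdzy \cite{Bur} showed that cut points exist. Lawler \cite{Law96a} expressed their dimension through the intersection exponent, and Holden, Lawler, Li and Sun \cite{HLLS} proved that they have a non-trivial Minkowski content.

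These results say how many cut points there are. They do not say how much of the path the cut points can take apart. Burdzy used them to disprove Mandelbrot's conjecture that the planar path is a Sierpi\'nski carpet, but the path could still \emph{contain} a set that no finite number of points disconnects. This does happen for other random curves with cut points, such as SLE$_\kappa$ with $\kappa$ slightly below $8$ \cite{LZ}. We show that it does not happen for Brownian motion in $\R^3$: the range is \emph{finitely ramified}, and local cut points suffice to take it apart. The proof gives the same property for critical clusters of the three-dimensional free field.

We now state the results. Write $B(x,N)$ for the closed cube with centre $x$ and side $2N$, and $B(N)=B(0,N)$. For a set $\omega$ of edges of $\Z^3$ and an integer $N\ge1$, let $F_N(\omega)$ be the least number of edges whose removal leaves no path in $\omega$ from $B(N)$ to $\partial B(2N)$. By Menger's theorem this is also the largest number of edge-disjoint such paths. Always $F_N\le CN^2$.

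Let $\phi$ be the Gaussian free field on the cable graph of $\Z^3$ (see Section \ref{sec:gff}), and let $\omega_h$ be the set of edges along which $\phi>h$. The critical level is $h=0$ \cite{Lup}. Our first theorem bounds the flow through the level set in the whole critical window.

\begin{thm}\label{thm:gff}
There exist $c,C>0$ such that for all $N,k\ge1$ and $0\le a\le N^{-1/2}$,
\begin{equation}\label{eq:tail}
\Prob[F_N(\omega_{-a})\ge k]\le C\exp(-ck^{1/9}).
\end{equation}
Moreover, for all $N\ge1$ and $a\ge0$,
\begin{equation}\label{eq:mean}
\E[F_N(\omega_{-a})]\le C(1+a^2N)^2 .
\end{equation}
\end{thm}

The correlation length at level $-a$ is $a^{-2}$ \cite{DPR1}, so \eqref{eq:mean} allows a bounded flow per correlation area. We do not prove a matching lower bound for large $a^2N$, and we have not optimized the exponent $1/9$.

The second theorem concerns random walk. Loop soups are normalized so that intensity $1/2$ corresponds to the free field.

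\begin{thm}\label{thm:rw}
Let $\omega$ be the set of edges traversed by a simple random walk on $\Z^3$, started anywhere and run forever, or by a loop of an independent loop soup of intensity $\alpha\in[0,1/2]$. Then $\Prob[F_N(\omega)\ge k]\le C\exp(-ck^{1/9})$ for all $N,k\ge1$, with universal constants.
\end{thm}

\begin{thm}\label{thm:bm}
Let $W$ be a Brownian motion in $\R^3$ and $\cR=W[0,\infty)$. Almost surely, for every compact set $E$ and every closed set $E'$ disjoint from $E$, there is a finite set of local cut points, disjoint from $E\cup E'$, that meets every continuous path in $\cR$ from $E$ to $E'$.
\end{thm}

In particular, every point of $\cR$ has arbitrarily small neighbourhoods in $\cR$ with finite boundary, so $W[0,1]$ is a regular curve in the sense of Menger. Every arc in $\cR$ contains a dense set of local cut points, and $\cR$ contains no homeomorphic copy of the Sierpi\'nski carpet or of the Menger sponge.

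The proof of Theorem \ref{thm:gff} has two steps. First we reveal the clusters of $\{\phi>h\}$ attached to the two sides of the annulus, where $h=t/\sqrt N$. Except with probability $Ce^{-ct}$ they stay close to those sides. We call them \emph{barriers}. Between the barriers we see a free field with boundary values at most $h$, in a domain over whose boundary we have no geometric control.

The second step works in every such domain. We explore the positive cluster of one barrier, and let $\kappa$ be its conductance to the other. A Gaussian inequality shows that the part of the cluster at capacitary distance $\rho$ from the second barrier contributes at most $Ch\sqrt\rho\,\E[\kappa]$ to $\E[\kappa]$. Summing over dyadic $\rho\le r$ gives
\[
\E[\kappa]\le CN^3r^{-2}+Ch\sqrt r\,\E[\kappa],
\]
and the last term can be absorbed when $r$ is a small multiple of $h^{-2}$. Each place where the cluster comes within distance $1/r$ of the second barrier contributes about $r$ to $\kappa$. So there are on average at most $C(N/r)^3\le Ct^6$ such places, whatever the value of $N$, and they form the cut.

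Finite ramification of critical clusters is an old hypothesis in physics \cite{GAMK}. For independent percolation it follows from the BK inequality whenever annulus crossing probabilities stay away from one. That argument fails here, because many disjoint crossings can run through a single loop or a single random walk. The closest results we know are those of Cai and Ding on crossing probabilities and single cut edges for the free field \cite{CD1,CD2}, and of Gao, Li and Li on local cut points in the three-dimensional loop soup \cite{GLL}. Distances in the range are studied in \cite{BH,Shi}. In the plane, finite ramification is tied to the question whether the holes of the path form a connected graph \cite[Open Problem (4)]{MP}; see \cite{GP} for SLE. We do not treat the plane, where the sum over scales above is not geometric.

Several ideas come from earlier work. Lemma \ref{lem:key} is a one-step form of the exploration martingale of \cite{LW,DW,DPR1}. Lemma \ref{lem:two} is a version of an estimate of Drewitz, Pr\'evost and Rodriguez \cite{DPR1}. Proposition \ref{prop:barrier} is related to the one-arm bounds of \cite{CD1,DPR2}; we prove it because we need all clusters crossing an annulus at once. The scales in Section \ref{sec:cut} resemble the capacitary radius of Maz'ya and Shubin \cite{MS}, and Lemma \ref{lem:stable} follows Lawler's hittability argument \cite{Law96b}.

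Section \ref{sec:gff} collects facts about the free field, Section \ref{sec:barrier} constructs the barriers, and Section \ref{sec:proofs} proves the theorems. The appendices contain auxiliary estimates for random walk and Brownian motion. Constants $c,C$ are positive and universal, and may change from line to line; numbered constants are fixed. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. Distances are in the sup norm unless we say otherwise.

\section{The free field on the cable graph}\label{sec:gff}

The cable graph $\G$ is the union of the unit segments joining neighbouring points of $\Z^3$. We also write $B(x,N)$ for the part of $\G$ in that cube. Put $\cE(f,g)=\int_\G f'g'$ and $\cE(f)=\cE(f,f)$. The Laplacian $\Delta g$ is the measure defined by $\cE(f,g)=-\int f\,d\Delta g$ for compactly supported $f$. Cable Brownian motion is the diffusion with generator $\Delta$; its successive distinct vertices form a simple random walk. The Green's function satisfies $G(x,y)\asymp(1+|x-y|)^{-1}$.

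For open $U\subset\G$, let $H_U$ be the completion under $\cE$ of the Lipschitz functions with compact support in $U$. For compact $D\subset U$ set
\[
\capa_U(D)=\min\{\cE(f):f\in H_U,\ f\ge1\text{ on }D\}.
\]
The minimizer is the probability of hitting $D$ before leaving $U$. Minus its Laplacian in $U$ is the equilibrium measure $e_D$, of total mass $\capa_U(D)$. We omit $U$ when $U=\G$. The free field in $U$ is the continuous centred Gaussian process with Cameron--Martin space $H_U$. Other boundary values are obtained by adding a harmonic function. A \emph{cluster} is a connected component.

We use three known facts.
\begin{itemize}
\item {\bf Strong Markov property} \cite{Lup}. A random compact set $K$ with finitely many components is a \emph{stopping set} if, for each open $O$, the event $\{K\subset O\}$ is determined by $\phi|_O$. Given $\cF_K=\sigma(K,\phi|_K)$, the field off $K$ is a free field with boundary values $\phi$. We write $u_K=\E[\phi\,|\,\cF_K]$.

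\item {\bf Isomorphism with interlacements} \cite{Lup,Szn}. Let $h\ge0$. Take on $\G$ a loop soup of intensity $1/2$ and an independent random interlacement of level $h^2/2$. The interlacement misses a compact set $D$ with probability $\exp(-h^2\capa(D)/2)$. These can be coupled with a free field $\phi$ on $\G$ so that their total local time is $(\phi+h)^2/2$. The sign of $\phi+h$ is constant on each cluster of trajectories. It is positive on clusters containing an interlacement trajectory, and is given by independent fair coins on the others. All clusters of $\{\phi\ne0\}$ are bounded.

\item {\bf Dynkin's isomorphism} \cite{MR}. For vertices $z,z'$ and bounded measurable $\Psi$,
\[
\E[\phi_z\phi_{z'}\Psi(\phi^2/2)]=G(z,z')\,\E[\Psi(\phi^2/2+L_\gamma)].
\]
Here $\gamma$ is an independent cable Brownian motion from $z$, conditioned to hit $z'$ and stopped at its last visit there. Its local time $L_\gamma$ is positive along every edge that it traverses.
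\end{itemize}

Let $\phi$ be a field in $U$ with zero boundary values, let $f\in H_U$ be non-zero, and let $K$ be a stopping set. The variable $X=\cE(f,\phi)$ is centred Gaussian with variance $\sigma^2=\cE(f)$. Given $\cF_K$, it is Gaussian with mean $M$ and variance $\sigma^2-V$, where
\begin{equation}\label{eq:MV}
M=\cE(f,u_K),\qquad V=\min\{\cE(g):g\in H_U,\ g=f\text{ on }K\}.
\end{equation}
In particular $V\ge\capa_U(K\cap D)$ if $f=1$ on a compact set $D$. If $\Psi(\phi)\ge0$ is $\cF_K$-measurable, the Cameron--Martin formula gives
\begin{equation}\label{eq:CM}
\E[\Psi(\phi-\lambda f)]=\E\big[\Psi(\phi)\,e^{-\lambda M-\lambda^2V/2}\big].
\end{equation}
The next inequality drives both steps of the proof. Write $x^-=\max(-x,0)$.

\begin{lemma}\label{lem:key}
Let $w=w(\phi)\ge0$ be integrable and $\cF_K$-measurable, and suppose that $\lambda\mapsto w(\phi+\lambda f)$ is non-increasing. Then
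\[
\E[wV]\le\sqrt{8\pi}\,\sigma\,\E[wM^-].
\]
\end{lemma}

\begin{proof}
The field $\phi-\sigma^{-2}Xf$ is independent of $X$. Given this field, $w$ and $X^-$ are non-increasing functions of $X$, and so are positively correlated. Hence $\E[wX^-]\ge\E[w]\,\sigma/\sqrt{2\pi}$. On the other hand,
\[
\E[X^-\,|\,\cF_K]\le M^-+\sqrt{(\sigma^2-V)/2\pi}.
\]
Combine the two bounds and use $\sigma-\sqrt{\sigma^2-V}\ge V/2\sigma$.
\end{proof}

From now on $\phi$ is the field on $\G$, except in Section \ref{sec:cut}.

\begin{lemma}\label{lem:two}
If $h\ge0$ and $z,z'$ are vertices at distance $R\ge10$, then
\[
\E\big[(\phi_z-h)(\phi_{z'}-h);\ z,z'\text{ lie in the same cluster of }\{\phi>h\}\big]\lesssim R^{-1}e^{-ch\sqrt R}.
\]
\end{lemma}

\begin{proof}
By the isomorphism with interlacements and symmetry, the clusters of $\{\phi>h\}$, carrying the field $\phi-h$, have the law of the clusters of $\{\phi>0\}$ that an independent interlacement misses, carrying the field $\phi$. Let $\cC$ be the closure of the cluster of $z$ in $\{\phi\ne0\}$. Distinct sign clusters have independent signs, so the expectation equals
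\[
\tfrac12\E\big[\phi_z\phi_{z'}e^{-h^2\capa(\cC)/2}\big]\le G(z,z')\,\E\big[e^{-h^2\capa(\gamma\cap\Z^3)/2}\big],
\]
where the inequality is Dynkin's isomorphism. Until it reaches distance $\lfloor R/2\rfloor$, the walk $\gamma$ has a bounded density with respect to simple random walk. Let $t=h\sqrt R$, which we may assume is at least $1$. By Lemma \ref{lem:cap}, $\capa(\gamma\cap\Z^3)\ge R/t$ except with probability $Ce^{-ct}$. The claim follows.
\end{proof}

\section{Barriers}\label{sec:barrier}

We say that a set \emph{crosses} the annulus $(x,n)$ if it meets both $B(x,n)$ and $\partial B(x,2n)$. Let $Z(n,h)$ be the expected number of clusters of $\{\phi>h\}$ that cross $(0,n)$.

\begin{prop}\label{prop:barrier}
There exist $t_0\ge1$ and $c_0,C_0>0$ such that $Z(N,t/\sqrt N)\le C_0e^{-c_0t}$ for all integers $N\ge100$ and all $t\ge t_0$.
\end{prop}

The proof is by induction on $N$. Clusters that are large in two distant places are controlled by Lemma \ref{lem:two}. A cluster that is small somewhere survives a large local increase of the level.

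Fix $h\ge0$ and an integer $n\ge100$. For a vertex $x$ and a cluster $\cC$ of $\{\phi>h\}$, put
\[
\Yc_x(\cC)=\frac1n\capa\big(\cC\cap\Z^3\cap B(x,4n)\big),\qquad
\Ym_x(\cC)=n^{-5/2}\sum_{z\in\cC\cap\Z^3\cap B(x,6n)}(\phi_z-h),
\]
and $Y_x=\Yc_x+\Ym_x$. We write $\cC_z$ for the cluster of a vertex $z$. Let $K$ be its closure, or $\{z\}$ if $\phi_z\le h$. This is a stopping set, and on $\{\phi_z>h\}$ we have
\[
u_K=(\phi-h)1_K+h\,\Prob_\cdot[\text{hit }K].
\]

For $j\in\{2,4\}$ fix a function $f_j:\G\to[0,1]$ that is linear on edges, equals $1$ on $B(x,jn)$ and vanishes outside $B(x,(j+1)n)$. Choose it with $|f_j'|\lesssim n^{-1}$, and with $|\Delta f_j|\lesssim n^{-2}$ at each vertex. Then $\cE(f_j)\lesssim n$. For $f=f_j$, on $\{\phi_z>h\}$, the mean in \eqref{eq:MV} satisfies
\begin{equation}\label{eq:Mbound}
\Big|M-h\int f\,de_K\Big|\lesssim\sqrt n\;\Ym_x(\cC_z).
\end{equation}

\begin{lemma}\label{lem:large}
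If $|x-y|\ge50n$, then $\E\sum_\cC Y_x(\cC)Y_y(\cC)\lesssim e^{-ch\sqrt n}$.
\end{lemma}

\begin{proof}
Summing Lemma \ref{lem:two} over $O(n^6)$ pairs gives $\E\sum_\cC\Ym_x\Ym_y\lesssim e^{-ch\sqrt n}$.

Take $f=f_4$ and a vertex $z\in B(y,6n)$. On $\{\phi_z>h\}$ we have $V\ge n\Yc_x(\cC_z)$, and $M^-\lesssim\sqrt n\,\Ym_x(\cC_z)$ by \eqref{eq:Mbound}. So Lemma \ref{lem:key} gives
\begin{equation}\label{eq:capmass}
\E[w\,\Yc_x(\cC_z)]\lesssim\E[w\,\Ym_x(\cC_z)]
\end{equation}
for each weight $w$ allowed there that vanishes on $\{\phi_z\le h\}$. We use the two weights
\[
w=n^{-5/2}(\phi_z-h)^+\qquad\text{and}\qquad w=n^{-1}e_D(z),\quad D=\cC_z\cap\Z^3\cap B(y,4n).
\]
Since $f(z)=0$, adding $\lambda f$ to the field does not change the first weight. It does not change whether $z\in D$ either. For $\lambda>0$ it can only enlarge $D$, which decreases $e_D(z)$. Thus both weights are allowed. Summing \eqref{eq:capmass} over $z$ gives
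\[
\E\sum_\cC\Ym_y\Yc_x\lesssim\E\sum_\cC\Ym_y\Ym_x,\qquad
\E\sum_\cC\Yc_y\Yc_x\lesssim\E\sum_\cC\Yc_y\Ym_x.
\]
The first inequality also holds with $x$ and $y$ exchanged. This bounds all four terms of $Y_xY_y$.
\end{proof}

\begin{lemma}\label{lem:small}
Let $0<s\le1$ and $\lambda=(sn)^{-1/2}$, and suppose $\lambda\ge h$. The expected number of clusters of $\{\phi>h\}$ that cross $(x,n)$ and have $Y_x\le s$ is at most $CZ(n,h+\lambda)$.
\end{lemma}

\begin{proof}
Take $f=f_2$, and suppose that $\cC_z$ is such a cluster. The set $D=K\cap\supp f$ lies within distance one of $\cC_z\cap\Z^3\cap B(x,4n)$, so $\capa(D)\lesssim sn$. Since $e_K(D)\le\capa(D)$, \eqref{eq:Mbound} gives $M\lesssim s\sqrt n+hsn$.

Let $q=Ge_D$ be the equilibrium potential of $D$. The function $fq$ equals $f$ on $K$. Also $\int_{B(x,3n)}G(y,\cdot)G(y',\cdot)\lesssim n$ for all $y,y'$. Hence
\[
V\le\cE(fq)\lesssim\capa(D)+n^{-2}\int_{B(x,3n)}q^2\lesssim\capa(D)+n^{-1}\capa(D)^2\lesssim sn.
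\]
It follows that $\lambda M+\lambda^2V/2\le C$.

Order the vertices. Apply \eqref{eq:CM} to the indicator that $\cC_z$ crosses $(x,n)$, has $Y_x\le s$, and has $z$ as its first vertex, and sum over $z$. We find that the expectation in the statement is at most $C$ times the expected number of clusters of $\{\phi>h+\lambda f\}$ that cross $(x,n)$.

Each of these contains a crossing path inside $B(x,2n)$, where $f=1$. As $f\le1$, it contains the whole cluster of that path in $\{\phi>h+\lambda\}$. Distinct clusters therefore give distinct crossing clusters of $\{\phi>h+\lambda\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:barrier}]
Let $h=t/\sqrt N$ with $t\ge1$. Every crossing cluster contains a vertex of $B(2N)$. So for $100\le N<10^4$ the Gaussian tail gives $Z(N,h)\lesssim e^{-ct^2}$.

For $N\ge10^4$ put $n=\lfloor N/100\rfloor$. Cover each of $\partial B(N+25n)$ and $\partial B(N+75n)$ by a bounded number of cubes $B(x,n)$ centred at its vertices. A cluster that crosses $(0,N)$ crosses an annulus $(x,n)$ from the first family and an annulus $(y,n)$ from the second. Let $s=1/4t^2$. Either $Y_xY_y\ge s^2$, or one of $Y_x,Y_y$ is less than $s$. Lemmas \ref{lem:large} and \ref{lem:small} give constants $c_1,C_1$ with
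\[
Z(N,t/\sqrt N)\le C_1t^4e^{-c_1t}+C_1Z(n,t'/\sqrt n),\qquad t'=h\sqrt n+2t\ge2t.
\]
Set $c_0=c_1/2$, and choose $t_0$ with $C_1e^{-c_0t_0}\le1/2$. Then choose $C_0$ so large that the claim holds for $N<10^4$ and that $C_1t^4e^{-c_0t}\le C_0/2$ for all $t\ge1$. If the claim holds for $n$ and $t\ge t_0$, the right side above is at most
\[
\tfrac12C_0e^{-c_0t}+C_1C_0e^{-2c_0t}\le C_0e^{-c_0t}.\qedhere
\]
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Cutting between two barriers}\label{sec:cut}

The main estimate requires no regularity of the barriers.

\begin{prop}\label{prop:cut}
There exist $\eps,C_2,C>0$ with the following property. Let $r\in[C_2,N]$ be a power of two and let $0<h\le\eps/\sqrt r$. Let $A,A'\subset\G$ be closed sets at distance at least $C_2r$, each of whose components contains a vertex. Suppose that $U=\G\setminus(A\cup A')$ lies in $B(N)$. Let $\phi$ be a free field in $U$ with boundary value $h$, extended by $h$ outside $U$. Then there is a random finite set $\Pi$ that meets every path in $\{\phi>0\}$ from $A'$ to $A$, and
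\[
\E|\Pi|\le C(N/r)^3.
\]
\end{prop}

\begin{proof}
{\bf Step 1: the cut.} Let $d(x)$ be the distance from $x$ to $A$ along the cables, and let $U_r=\{x\in U:d(x)\ge1/r\}$. Let $K$ be the closure of the set of points of $U_r$ that are joined to $A'$ by a path in $(U_r\cup A')\cap\{\phi>0\}$. This is a stopping set, and $\phi\ge0$ on $K$. Define
\[
\Pi=K\cap\{d=1/r\}.
\]
A positive path from $A'$ to $A$ is in $\Pi$ when it first reaches $\{d=1/r\}$.

Let $q(x)$ be the probability that cable Brownian motion from $x$ hits $K\cup A'$ before $A$, and put $\kappa=\cE(q)$. Then $\kappa$ is the least energy of a function that vanishes on $A$ and is at least $1$ on $K\cup A'$. Testing with $\min(1,rd)$ shows that $\kappa$ is bounded by a deterministic number. For $y\in\partial A$, let $J(y)\ge0$ be the sum of the derivatives of $q$ in the directions that leave $A$. We regard $J$ as a measure; its total mass is $\kappa$.

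The set $A$ meets each edge in at most two intervals, so each edge carries a bounded number of points of $\Pi$. Each point of $\Pi$ is joined to $A$ by a path of length $1/r$, along which $q$ has energy at least $r$. These paths have bounded overlap. Hence
\begin{equation}\label{eq:count}
|\Pi|\lesssim\kappa/r.
\end{equation}

{\bf Step 2: scales.} For $\rho\ge1$, let $v_\rho(x)$ be the probability that cable Brownian motion from $x$ avoids $A$ up to an independent exponential time of mean $\rho^2$. It decreases in $\rho$, vanishes on $A$, and satisfies $-\Delta v_\rho=\rho^{-2}(1-v_\rho)$ off $A$. Given a cube of side $R\ge\rho$, let $\chi:\G\to[0,1]$ equal $1$ on it, vanish at distance $R$ from it, and satisfy $|\chi'|\le1/R$. Then
\begin{equation}\label{eq:cacc}
\cE(\chi v_\rho)=\cE(v_\rho,\chi^2v_\rho)+\int v_\rho^2(\chi')^2\lesssim R^3/\rho^2.
\end{equation}

Choose $C_3\ge1$ such that, for all $x$ and $\rho\ge1$, the motion from $x$ leaves $B(x,C_3\rho)$ before an exponential time of mean $4\rho^2$ with probability at most $1/4$. Then
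\begin{equation}\label{eq:exposed}
v_{2\rho}(x)\le\tfrac12\quad\Longrightarrow\quad\Prob_x[\text{hit $A$ before leaving }B(x,C_3\rho)]\ge\tfrac14 .
\end{equation}
We take $C_2=100C_3$. In particular $v_r\ge3/4$ on $A'$. So the function $g_0=\min(1,2v_r)$ vanishes on $A$, and equals $1$ on $A'$ and on $\{v_r\ge1/2\}$. By \eqref{eq:cacc},
\begin{equation}\label{eq:g0}
\cE(g_0)\lesssim N^3/r^2.
\end{equation}

The set $U_r\cap\{v_r<1/2\}$ is covered by compact sets of the following two kinds.
\begin{itemize}
\item For $\rho\in\{1,2,4,\dots,r/2\}$ and each cube $Q$ of a tiling of side $\rho$, the set
\[
D=Q\cap U_r\cap\{v_\rho\ge1/2\ge v_{2\rho}\}.
\]
Testing with $2\chi v_\rho$ and using \eqref{eq:cacc} gives $\capa_U(D)\lesssim\rho$.
\item For each cube $Q$ of a tiling of side $\rho=1$, the set
\[
D=Q\cap U_r\cap\{v_1\le1/2\}.
\]
Testing with $\chi\min(1,rd)$ gives $\capa_U(D)\lesssim r$. Indeed, the part of $\{0<d<1/r\}$ near $Q$ has length $O(1/r)$.
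\end{itemize}
We keep only the non-empty sets. For each of them let $Q^*$ be the closed $C_3\rho$-neighbourhood of $Q$. By \eqref{eq:exposed}, $Q^*$ meets $A$, and so it misses $A'$. The test functions above therefore belong to $H_U$. Moreover, the harmonic function
\[
H(x)=\Prob_x[\text{exit $U$ through }A\cap Q^*]
\]
is at least $1/4$ on $D$.

{\bf Step 3: the cost of one set.} Fix such a set $D$. Let $f$ be its equilibrium potential in $U$ and $e_D$ its equilibrium measure. We claim that
\begin{equation}\label{eq:flux}
\int q\,de_D\le4J(Q^*).
\end{equation}
By the maximum principle $f\le4H$ in $U$, and both functions vanish on $A'$. Let $\nu=-\Delta q$ in $U$, which is a positive measure. For a function $g$, write $\partial g$ for the sum of its derivatives into $U$ at the points of $\partial A'$. Green's formula, applied to $q$ and $f$ and then to $q$ and $H$, gives
\[
\int q\,de_D=\int f\,d\nu+\partial f\le4\Big(\int H\,d\nu+\partial H\Big)=4J(Q^*).
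\]
This proves \eqref{eq:flux}.

Now apply Lemma \ref{lem:key} to the field $\phi-h$, with this $f$ and $w=1$. The conditional mean $u_K$ of $\phi$ equals $h$ on $A$, is non-negative on $K\cup A'$, and is harmonic elsewhere. Hence $u_K-h\ge-hq$, and by \eqref{eq:flux},
\[
M=\int(u_K-h)\,de_D\ge-4hJ(Q^*).
\]
Since $\sigma^2=\capa_U(D)$ and $V\ge\capa_U(K\cap D)$, we obtain
\begin{equation}\label{eq:one}
\E[\capa_U(K\cap D)]\lesssim h\sqrt{\capa_U(D)}\;\E[J(Q^*)].
\end{equation}

{\bf Step 4: summation.} Take the maximum of $g_0$ and the equilibrium potentials of all the sets $K\cap D$. This function vanishes on $A$ and equals $1$ on $K\cup A'$. Therefore
\[
\kappa\le\cE(g_0)+\sum_D\capa_U(K\cap D).
\]
For each tiling the cubes $Q^*$ have bounded overlap, so $\sum_QJ(Q^*)\lesssim\kappa$. By \eqref{eq:g0} and \eqref{eq:one},
\[
\E[\kappa]\le\frac{CN^3}{r^2}+Ch\Big(\sqrt r+\sum_{\rho=1,2,4,\dots,r/2}\sqrt\rho\Big)\E[\kappa]\le\frac{CN^3}{r^2}+C\eps\,\E[\kappa].
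\]
The constant does not depend on $\eps$, and $\E[\kappa]$ is finite. For small $\eps$ we conclude that $\E[\kappa]\lesssim N^3/r^2$. Together with \eqref{eq:count}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gff}}

It suffices for \eqref{eq:tail} to show that, for all sufficiently large integers $m$,
\begin{equation}\label{eq:m}
\Prob[F_N(\omega_{-a})>Cm^9]\le Ce^{-cm}.
\end{equation}
We may assume $N\ge C_4m^3$ for a large constant $C_4$, since otherwise $F_N\lesssim N^2\lesssim m^6$. Put
\[
n=\lfloor N/m\rfloor,\qquad h=m/\sqrt n,\qquad\Sigma_i=\partial B(N+in),\quad0\le i\le m.
\]
Let $\cA_i$ be the union of $\Sigma_i$ and the closures of the clusters of $\{\phi>h\}$ that meet it. Then $\cA=\bigcup_i\cA_i$ is a stopping set, and $\phi\le h$ on its boundary.

Let $\Omega\in\cF_\cA$ be the event that each $\cA_i$ lies within distance $n/3$ of $\Sigma_i$. If $\Omega$ fails, some cluster of $\{\phi>h\}$ crosses one of $O(m^3)$ fixed annuli $(x,\lfloor n/10\rfloor)$. Proposition \ref{prop:barrier} gives
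\[
\Prob[\Omega^c]\lesssim m^3e^{-cm}.
\]

Condition on $\cF_\cA$ and suppose that $\Omega$ holds. For $1\le i\le m$, let $A$ be the union of $\cA_{i-1}$ with everything inside $\Sigma_{i-1}$. Let $A'$ be the union of $\cA_i$ with everything outside $\Sigma_i$. These sets are connected and at distance at least $n/3$. Let $U_i\subset B(2N)$ be the complement of their union. The restrictions of $\phi+a$ to $U_1,\dots,U_m$ are independent free fields, with boundary values at most $h+a\le2h$. We add non-negative harmonic functions to raise these boundary values to $2h$. This only enlarges the positive sets.

Let $r$ be the largest power of two with $2h\sqrt r\le\eps$, so that $r\asymp n/m^2$. For large $C_4$ and $m$ we have $C_2\le r\le n/(3C_2)$. Proposition \ref{prop:cut} provides conditionally independent sets $\Pi_1,\dots,\Pi_m$, each with conditional mean size at most $C(N/r)^3\lesssim m^9$.

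Every path in $\omega_{-a}$ from $B(N)$ to $\partial B(2N)$ meets each $\Pi_i$, and a point lies on at most six edges. Hence $F_N(\omega_{-a})\le6\min_i|\Pi_i|$. By Markov's inequality and independence, this exceeds $Cm^9$ with conditional probability at most $2^{-m}$. This proves \eqref{eq:m}.

For \eqref{eq:mean}, the case $a^2N\le1$ follows from \eqref{eq:tail}, and the case $a\ge1/10$ follows from $F_N\lesssim N^2$. Otherwise put $n=\lfloor a^{-2}/10\rfloor$, and cover $\partial B(\lfloor3N/2\rfloor)$ by $O((N/n)^2)$ cubes $B(x,n)$ centred at its vertices. Every crossing of $(0,N)$ crosses one of the annuli $(x,n)$. So the union of minimal cuts for these annuli is a cut for $(0,N)$. Each of them has bounded mean size by \eqref{eq:tail}. \qed

\subsection{Proof of Theorem \ref{thm:rw}}

By monotonicity we may take $\alpha=1/2$. Let $a=N^{-1/2}$. Let $\omega'$ be the set of edges traversed by the loop soup or by an independent interlacement of level $a^2/2$. In the coupling of Section \ref{sec:gff}, each path in $\omega'$ lies in $\{\phi>-a\}$ or in $\{\phi<-a\}\subset\{-\phi>0\}$. Two applications of Theorem \ref{thm:gff} give the required tail for $F_N(\omega')$.

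Suppose first that the walk starts outside $B(20N)$. Its hitting distribution on $B(2N)$ is at most a constant times the normalized equilibrium measure of that cube \cite[Section 6.5]{LL}. An interlacement trajectory that hits the cube enters it according to this measure, and then continues as a simple random walk. Such a trajectory is present with probability at least $c$, because $a^2\capa(B(2N))\asymp1$. Since $F_N$ is increasing and depends only on edges in $B(2N)$,
\[
\Prob[F_N(\omega)\ge k]\lesssim\Prob[F_N(\omega')\ge k].
\]

For a general starting point we may assume $N\ge1000$. Let $n=\lfloor N/200\rfloor$. One of $\partial B(N+50n)$ and $\partial B(N+150n)$ is at distance at least $50n$ from the starting point. Cover it by a bounded number of cubes $B(x,n)$ centred at its vertices. Apply the first case to each annulus $(x,n)$, and take the union of the cuts. \qed

\subsection{Proof of Theorem \ref{thm:bm}}

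Let $W(0)=0$. By the Skorokhod embedding we can couple $W$ with simple random walks $S^N$ so that, for each $T$,
\begin{equation}\label{eq:couple}
\Prob\Big[\sup_{t\le T}\big|S^N(\lfloor3N^2t\rfloor)-NW(t)\big|>N^{2/3}\Big]\longrightarrow0.
\end{equation}
For an interval $I=[s,t]$, write $I^+=[s,2t-s]$ and $S^N[I]=\{S^N(\lfloor3N^2u\rfloor):u\in I\}$. Lemma \ref{lem:stable} shows that for fixed $I,J$,
\begin{equation}\label{eq:stable}
\Prob\big[W(I)\cap W(J)\ne\emptyset,\ S^N[I^+]\cap S^N[J^+]=\emptyset\big]\longrightarrow0.
\end{equation}

We first cut a single annulus. Fix $x\in\mathbb Q^3$ and a rational $\ell>0$, and consider $N$ for which $Nx\in\Z^3$ and $N\ell\in\Z$. Pass to a subsequence along which, almost surely, each of the events in \eqref{eq:couple} and \eqref{eq:stable} with rational $T,I,J$ occurs only finitely often.

Choose a minimal edge cut of the annulus $(Nx,N\ell)$ for the trace of $S^N$. Let $\Pi_N\subset B(x,2\ell)$ be the set of midpoints of its edges, divided by $N$. By Theorem \ref{thm:rw} and Fatou's lemma, $\liminf|\Pi_N|<\infty$ almost surely. Along a further random subsequence, $\Pi_N$ converges to a finite, possibly empty, set $\Pi\subset B(x,2\ell)$.

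We claim that $\Pi$ meets every path $\eta$ in $\cR$ from the interior of $B(x,\ell)$ to the complement of $B(x,2\ell)$. Suppose that $\eta$ avoids $\Pi$. Choose $\delta>0$ such that $2\delta$ is less than the distance from $\eta$ to $\Pi$, and less than the distance from each end of $\eta$ to the annulus between the two cubes. By transience, $\eta\subset W[0,T]$ for some integer $T$. Split $[0,T]$ into equal closed intervals $I$, so short that each $W(I^+)$ has diameter less than $\delta$.

The sets $W(I)$ that meet $\eta$ form a finite closed cover of a connected set. So there is a chain $I_1,\dots,I_p$ of such intervals with $W(I_j)\cap W(I_{j+1})\ne\emptyset$, such that $W(I_1)$ and $W(I_p)$ contain the two ends of $\eta$. For large $N$ in our subsequence, consecutive pieces $S^N[I_j^+]$ intersect. Their union then contains a crossing of $(Nx,N\ell)$ that uses no edge of the cut. This contradiction proves the claim.

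Almost surely the claim holds for all rational $x$ and $\ell$. Given $E$ and $E'$, choose a bounded open set $O\supset E$ whose closure misses $E'$. Cover $\partial O$ by the interiors of finitely many rational cubes $B(x,\ell)$ for which $B(x,2\ell)$ misses $E\cup E'$. The union of the corresponding sets $\Pi$ is finite, misses $E\cup E'$, and meets every path in $\cR$ from $E$ to $E'$. Let $\Pi_0$ be a minimal subset with this last property.

It remains to show that each $p\in\Pi_0$ is a local cut point. Almost surely $W$ has no triple points \cite{DEKT} and does not return to $0$. Let $\mathcal N_\delta$ be the image under $W$ of the times within $\delta$ of a visit to $p$. This set contains a neighbourhood of $p$ in $\cR$. For small $\delta$ it misses $E\cup E'$ and $\Pi_0\setminus\{p\}$.

Suppose that $p$ is not a local cut point. Then $\mathcal N_\delta\setminus\{p\}$ is path connected for small $\delta$. This is immediate if $p$ is visited once, and it is Lemma \ref{lem:double} if $p$ is visited twice. By minimality, some path from $E$ to $E'$ meets $\Pi_0$ only at $p$. We can reroute it inside $\mathcal N_\delta\setminus\{p\}$, from just before its first visit to $p$ to just after its last. The new path avoids $\Pi_0$, which is a contradiction. \qed

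\appendix
\section{Some random walk estimates}

\begin{lemma}\label{lem:cap}
Let $\gamma$ be the range of a simple random walk on $\Z^3$, stopped when it has moved a distance $R\ge1$. Then $\Prob[\capa(\gamma)\le sR]\le Ce^{-c/s}$ for all $s>0$.
\end{lemma}

\begin{proof}
The range of the first $k$ steps has capacity at least $k^2/\sum_{i,j<k}G(S_i,S_j)$, and this sum has mean $O(k^{3/2})$. Take $k$ to be a small multiple of $\rho^2$, rounded up. We find $c_2>0$ such that, for every integer $\rho\ge1$, a walk stopped at distance $\rho$ has capacity greater than $c_2\rho$ with probability at least $c_2$.

If $sR<\capa(\{0\})$ there is nothing to prove. Otherwise let $\rho=\lceil sR/c_2\rceil\lesssim sR$. The walk makes at least $\lfloor R/\rho\rfloor$ successive displacements of size $\rho$, and they are independent. If $\capa(\gamma)\le sR$, then each of them has capacity at most $c_2\rho$. This has probability at most $(1-c_2)^{\lfloor R/\rho\rfloor}$.
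\end{proof}

\begin{lemma}\label{lem:stable}
Under a coupling satisfying \eqref{eq:couple}, the limit \eqref{eq:stable} holds for all non-degenerate closed intervals $I,J$.
\end{lemma}

\begin{proof}
We may assume that $I^+$ ends before $J$ begins, since the event is empty when $I^+$ and $J^+$ overlap. Put $L=\lfloor(\log N)/100\rfloor$ and $\rho_j=\lceil100^jN^{2/3}\rceil$. For large $N$ we have $\rho_{L+1}\le N^{5/6}$. With probability tending to one, from every time in $I\cup J$ the walk travels a distance $10N^{5/6}$ before the end of the corresponding interval $I^+$ or $J^+$.

Consider a step of the walk in $I$, with position $z$. For $1\le j\le L$, let $\gamma_j$ be the piece that starts at the next exit from $B(z,\rho_j)$ and ends after a displacement $\rho_j$. It lies in $B(z,3\rho_j)$. Call it \emph{thin} if $\capa(\gamma_j)\le s\rho_j$. By Lemma \ref{lem:cap} and the strong Markov property, at least half of the pieces are thin with probability at most $2^L(Ce^{-c/s})^{L/2}$. We fix $s$ so that this is at most $N^{-3}$ for large $N$. Then, with probability tending to one, each of the $O(N^2)$ steps in $I$ is followed within $I^+$ by at least $L/2$ pieces that are not thin.

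Condition on the walk up to the end of $I^+$, and suppose that this holds. If $W(I)$ meets $W(J)$, then outside the event in \eqref{eq:couple} the walk comes within distance $2N^{2/3}$ of some $z\in S^N[I]$ during $J$. Stop it at the first such time. Between its subsequent exits from $B(z,\rho_j)$ and from $B(z,\rho_{j+1})$, it hits $\gamma_j$ with conditional probability at least $cs$ whenever $\gamma_j$ is not thin. So it misses all the pieces with probability at most $(1-cs)^{L/2}$, which tends to zero.
\end{proof}

\section{Double points do not separate}

Consider two independent packets of $j$ and $k$ Brownian motions in $\R^3$, all started within distance $\theta$ of one another and run for a fixed time. As $\theta\to0$, the probability that the packets are disjoint is at most $\theta^{\xi(j,k)+o(1)}$, uniformly in the starting points. Here $\xi$ is the intersection exponent. It is known that $\xi(1,2)=\xi(2,1)=1$ \cite{Law91}. Also $\xi(j,\cdot)$ is non-decreasing and strictly concave \cite{Law98}, hence strictly increasing. Thus
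\[
\xi_*:=\min\{\xi(1,3),\xi(2,2)\}>1.
\]

\begin{lemma}\label{lem:double}
Almost surely, whenever $p=W(s)=W(t)$ with $0<s<t$, the set
\[
W\big([s-\delta,s+\delta]\cup[t-\delta,t+\delta]\big)\setminus\{p\}
\]
is path connected for all sufficiently small $\delta$.
\end{lemma}

\begin{proof}
Since $p$ is visited only twice, the set is a union of four path connected arms. If it is not path connected, the arms split into two non-empty groups with disjoint unions. This remains true when $\delta$ is decreased. So we may fix rational $\delta$ and $T$, and consider only $\delta<s<s+4\delta<t<T$.

Let $\eta,\theta>0$ be small. Choose multiples $s',t'$ of $\theta^2$ with $|s-s'|,|t-t'|<\theta^2$. Consider the four paths
\[
W(s'\pm(\theta^2+u)),\qquad W(t'\pm(\theta^2+u)),\qquad0\le u\le\delta/2.
\]
They lie in the four arms. For small $\theta$, L\'evy's modulus of continuity shows that they start within $\theta^{1-\eta}$ of one another.

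For fixed $s',t'$, the increments of these paths are independent Brownian motions. Given all increments of $W$ outside $[s'+\delta,t'-\delta]$, the vector $W(t')-W(s')$ has a bounded density. So the four paths start this close together and split into two disjoint groups with probability at most $\theta^{(1-\eta)(3+\xi_*)+o(1)}$. There are $O(\theta^{-4})$ pairs $(s',t')$. Since $\xi_*>1$, the union bound tends to zero with $\theta$ when $\eta$ is small.
\end{proof}

\end{document}
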